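# The non-polynomial q-Askey scheme in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lenells and Roussillon showed that the Virasoro fusion kernel and its confluent limits satisfy four difference equations and reduce to Askey–Wilson, continuous dual q-Hahn and big q-Jacobi polynomials. We extend these theorems from rank one to the root system $BC_n$, for every $n$. We construct a self-dual, Weyl-invariant meromorphic joint eigenfunction of the $4n$ hyperbolic van Diejen operators, characterize it uniquely, and locate its possible poles. It reduces to products of two Koornwinder polynomials. Its confluent limits exist and reduce to multivariable continuous dual q-Hahn and big q-Jacobi polynomials. All five couplings are free, and $b$ is any number with $\operatorname{Re}b>0$, so $|q|=1$ and roots of unity are included.

## 1. Introduction

### 1.1 Previous results

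The Virasoro fusion kernel is, up to normalization, Ruijsenaars' hypergeometric function [Ru, Ro1], which reduces to the Askey–Wilson polynomials. Lenells and Roussillon [LR1, Theorems 3.2, 3.4, 5.4, 6.2] proved that its confluent limits $\mathcal C_k$ satisfy four difference equations. For $b>0$ with $b^2$ irrational, they proved that the $\mathcal C_k$ reduce to continuous dual q-Hahn and big q-Jacobi polynomials. They constructed the lower levels of the scheme in [LR2]. All of this is in rank one.

In higher rank the following is known.

- In type A, hyperbolic joint eigenfunctions were constructed by Hallnäs and Ruijsenaars [HR]. Their duality and completeness were proved by Belousov, Derkachov, Kharchev and Khoroshkin [BDKK].
- For general root systems there is a non-polynomial theory with a single base $0<q<1$; see Stokman [St]. It does not cover $|q|=1$ or the modular dual equations.
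- Eigenfunctions of the non-relativistic $BC_n$ Toda chain were constructed in [BDK].
- Groenevelt and Ledoux [GL] recently constructed multivariate analogues of Ruijsenaars' function as nested products of rank-one functions. As they point out, these are distinct from Weyl-invariant eigenfunctions of the van Diejen system.

To my knowledge, such eigenfunctions of the hyperbolic $BC_n$ system with general couplings have not been constructed for any $n\ge2$. Theorems A and B construct them and their confluences. We do not obtain an integral representation or a Plancherel formula.

### 1.2 Notation

Let $W$ be the group of signed permutations of $n$ coordinates. Put $e(x)=e^{2\pi ix}$, applied componentwise to vectors. Let
$$\operatorname{Re}b>0,\qquad Q=b+b^{-1},\qquad \Lambda=b\mathbb Z_{\ge0}+b^{-1}\mathbb Z_{\ge0}.$$
The couplings are $\kappa=(\gamma_0,\gamma_1,\gamma_2,\gamma_3,g)\in\mathbb C^5$. The dual couplings $\hat\kappa$ are
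$$\hat\gamma_0=\tfrac12(\gamma_0+\gamma_1+\gamma_2+\gamma_3-Q),\qquad \hat\gamma_r=\gamma_0+\gamma_r-\hat\gamma_0\ \ (r=1,2,3),\qquad \hat g=g.$$
**A hat on any object means $\kappa\to\hat\kappa$, and a tilde means $b\to b^{-1}$.** For $u,v\in\mathbb C^n$ put
$$\rho_j=\gamma_0+(n-j)g,\quad q=e(b^2),\quad t=e(bg),\quad a_r=e(b\gamma_r),\quad \tau=e(b\rho),\quad X=e(bu),\quad Y=e(bv).$$

Let $P_\lambda(X)$ be the Koornwinder polynomial [Ko] with parameters $a_0,\dots,a_3,q,t$, normalized by $P_\lambda(\tau)=1$. Write $T^\nu f(u)=f(u+b\nu)$. For each $W$-invariant Laurent polynomial $p$ there is a $W$-invariant difference operator $D_p$ with
$$D_pP_\lambda=p(\hat\tau q^\lambda)P_\lambda,$$
and $p\mapsto D_p$ is an algebra homomorphism [vD1]. Put $p_N(y)=\sum_j(y_j^N+y_j^{-N})$. Then
$$D_{p_1}=p_1(\hat\tau)+\sum_\eta A_\eta(X)(T^\eta-1),\qquad A_{\pm\mathbf e_j}=\mathsf a(X_j^{\pm1})\prod_{k\ne j}\mathsf t(X_j^{\pm1}X_k)\,\mathsf t(X_j^{\pm1}/X_k),$$
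where $\eta$ always runs over the signed unit vectors $\pm\mathbf e_j$, and
$$\mathsf a(y)=\frac{\prod_{r=0}^3(1-a_ry)}{\hat a_0(1-y^2)(1-qy^2)},\qquad \mathsf t(y)=\frac{1-ty}{t^{1/2}(1-y)}.$$

Let $\mathsf E(x)=1/\Gamma_2(Q-x\,|\,b,b^{-1})$, where $\Gamma_2$ is Barnes' double gamma function. It is holomorphic in $(b,x)$, with zeros at $x\in Q+\Lambda$. With $s_b$ as in [LR1], put
$$\phi(x)=e^{i\pi y^2/2+i\pi(b^2+b^{-2})/24}s_b(y),\qquad y=i(Q/2-x).$$
This is a form of Faddeev's quantum dilogarithm. It has zeros at $-\Lambda$ and poles at $Q+\Lambda$, and $\mathsf E\phi$ is holomorphic. It satisfies
$$\tilde\phi=\phi,\qquad \phi(x)=(1-e(bx))\phi(x+b),\qquad \lim_{L\to+\infty}\phi(x+iL)=1,$$
the limit being locally uniform in $(b,x)$. With $\pm$ denoting a product over all signs, define
$$E(u)=\prod_{j,r}\mathsf E(\gamma_r\pm u_j)\prod_{j<k}\mathsf E(g\pm u_j\pm u_k),\qquad c(u)=\prod_j\frac{\prod_r\phi(\gamma_r+u_j)}{\phi(2u_j)}\prod_{j<k}\frac{\phi(g+u_j\pm u_k)}{\phi(u_j\pm u_k)}.$$
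The product $c(\rho)$ telescopes:
$$\mathcal N:=c(\rho)=\prod_{j=1}^n\Big(\frac{\phi(jg)}{\phi(g)}\prod_{r=1}^3\phi\big(\gamma_0+\gamma_r+(j-1)g\big)\Big)=\hat c(\hat\rho).$$

### 1.3 Results

**Theorem A.** For every $n\ge1$ there is a unique meromorphic function $R(u,v)=R(b,\kappa;u,v)$ on $\{\operatorname{Re}b>0\}\times\mathbb C^5\times\mathbb C^{2n}$ with the following three properties.

(a) $\mathcal N E(u)\hat E(v)R(u,v)$ is holomorphic in all variables.

(b) For every invariant $p$, with the hatted operators acting on $v$,
$$D_pR=p(Y)R,\qquad \tilde D_pR=p(\tilde Y)R,\qquad \hat D_pR=p(X)R,\qquad \tilde{\hat D}_pR=p(\tilde X)R.$$

(c) $R(\rho,v)=1$.

This function also satisfies:

(d) $R$ is $W$-invariant in $u$ and in $v$, $\tilde R=R$, and $R(u,v)=\hat R(v,u)$.

(e) For all partitions $\lambda,\lambda'$ with at most $n$ parts,
$$R(u,\hat\rho+b\lambda+b^{-1}\lambda')=P_\lambda(X)\,\tilde P_{\lambda'}(\tilde X).$$

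At the point $v$ in (e), each argument of $\mathsf E$ in $\hat E(v)$ either lies in $-\Lambda$ or is a nonconstant affine function of $\kappa$. So for every fixed $b$, including rational $b^2$, the factor $\mathcal N\hat E(v)$ is finite and nonzero off a locally finite family of hyperplanes in $\kappa$. There (e) is an identity between actual values.

For the confluences, fix a nonempty set $I\subset\{1,2,3\}$ and put
$$\hat\gamma_r=Q/2+iL\quad(r\in I),\qquad u_j=x_j+\gamma_0,\qquad Z=e(bx),\qquad \rho^\circ_j=(n-j)g.$$
We keep $b,g,x,v$ and the other $\hat\gamma_r$ fixed. Let $E^I(x)$ and $\hat E^I(v)$ be the products of those factors of $E(u)$ and $\hat E(v)$ that do not depend on $L$. Let $\mathrm{el}_m$ be the $m$-th elementary symmetric polynomial, and put $\mathsf s_m(y)=\mathrm{el}_m(y_1+y_1^{-1},\dots,y_n+y_n^{-1})$.

**Theorem B.** As $L\to+\infty$, the function $\mathcal NE^I(x)\hat E^I(v)R(u,v)$ converges locally uniformly in all remaining variables. Thus $\mathcal C(x,v)=\lim R(u,v)$ is meromorphic. It is symmetric in $x$ and $W$-invariant in $v$.

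The limits $D^I_m=\lim D_{\mathsf s_m}$ and $\hat D^I_m=\lim a_0^m\hat D_{\mathsf s_m}$ exist. The function $\mathcal C$ satisfies
$$D^I_m\mathcal C=\mathsf s_m(Y)\,\mathcal C,\qquad \hat D^I_m\mathcal C=\mathrm{el}_m(Z^{-1})\,\mathcal C\qquad(1\le m\le n),$$
and the $2n$ equations obtained by $b\to b^{-1}$. For every $b$ and generic remaining couplings,
$$\mathcal C(\rho^\circ+b\lambda+b^{-1}\lambda',v)=H_\lambda(Y)\tilde H_{\lambda'}(\tilde Y),\qquad \mathcal C(x,\hat\rho+b\lambda+b^{-1}\lambda')=J_\lambda(Z^{-1})\tilde J_{\lambda'}(\tilde Z^{-1}),$$
where $H_\lambda=\lim\hat P_\lambda$ and $J_\lambda(y)=\lim P_\lambda(y/a_0)$.

The same holds as $L\to-\infty$, with all multiplicative parameters and variables inverted.

Take $I=\{3\}$. Then $H_\lambda$ is $\hat P_\lambda$ at $\hat a_3=0$, the multivariable continuous dual q-Hahn polynomial. Also
$$(a_1,a_2,a_3)=\Big(\frac{\alpha q}{a_0},\frac{\gamma q}{a_0},\frac{a_0\beta}{\gamma}\Big),\qquad \alpha=\frac{\hat a_0\hat a_1}q,\quad\beta=\frac{\hat a_0}{\hat a_1},\quad\gamma=\frac{\hat a_0\hat a_2}q,$$
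and $a_0\to0$. So $J_\lambda$ is the multivariable big q-Jacobi polynomial [SK]. For $|I|=2$ and $|I|=3$, the $H_\lambda$ are the multivariable Al-Salam–Chihara and continuous big q-Hermite polynomials.

**The case $n=1$.** In the notation of [LR1], put $u=-i\sigma_t$, $v=-i\sigma_s$ and
$$(\gamma_0,\gamma_1,\gamma_2,\gamma_3)=\tfrac Q2(1,1,1,1)-i(\theta_t+\theta_1,\ \theta_0-\theta_\infty,\ \theta_t-\theta_1,\ \theta_0+\theta_\infty).$$
By [Ru], Ruijsenaars' function has the poles, equations and normalization required in Proposition 9 below. Hence $R$ is the renormalized fusion kernel. For $I=\{3\}$, the limits $L\to\pm\infty$ are the two confluences that define $\mathcal C_k$ for odd and even $k$. So, up to normalization and signs of the $\theta$'s, the main theorems of [LR1] are the case $n=1$.

### 1.4 Method

We define $R$ as a sum over $W$ of products of two Harish-Chandra series, with bases $q$ and $\tilde q$. Factorized expressions of this kind appear in rank one in [vdB, DKKSS, Ro2]. The difficulty is that the terms have poles accumulating at every real $b$. Section 3 shows that these poles cancel in finite groups. Section 4 proves Theorem A for non-real $b$. Section 5 crosses the real axis by a subharmonicity argument that needs no Diophantine condition. Section 6 proves Theorem B.

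"Generic" means outside a countable union of proper analytic subsets. We write $\omega=(b,\kappa,v)$.

## 2. The formal solution

We use three published facts. They are identities over the field of rational functions in the multiplicative parameters.

**(K1)** [vD1; vD2, §3]. The operator $D_{\mathsf s_m}$ involves only shifts $T^\nu$ with $\nu\in\{0,\pm1\}^n$ and $\|\nu\|_1\le m$. Its coefficients are integer polynomials in the quantities $\mathsf a(X_j^{\pm1})$, $\hat\tau_j+\hat\tau_j^{-1}$ and $\mathsf t(q^kX_j^{\pm1}X_l^{\pm1})$. They are homogeneous of degree $m$ in the first two kinds jointly.

**(K2)** [vD2, §§4–5], extended to all couplings by [Sa, Corollary 7.5]. The coefficient of $X^{-\lambda}$ in $P_\lambda$ is $\tau^\lambda\hat c(\hat\rho+b\lambda)/\hat c(\hat\rho)$. If $\hat D_p=\sum_\nu\hat d_\nu(Y)T^\nu$ and $\lambda$ is far from the walls, then
$$p(X)P_\lambda=\sum_\nu\hat d_\nu(\hat\tau q^\lambda)P_{\lambda+\nu}.$$

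**(K3)** [Sa, §2.4, Theorems 3.1 and 4.2]. Let $\mathcal H$ be the subring of the double affine Hecke algebra generated by $\mathbf T_0^{\pm1},\dots,\mathbf T_n^{\pm1}$ and the $X_j^{\pm1}$, over the Laurent polynomials in the square roots of Sahi's six parameters. It acts faithfully by difference-reflection operators whose denominators are products of factors $1-q^kX^\alpha$ with $\alpha\ne0$. The generator $\mathbf T_j$ commutes with $s_j$-invariant Laurent polynomials. Here $s_1,\dots,s_n$ generate $W$, and $s_0X_1=q/X_1$. There are commuting $\mathbf Y_j\in\mathcal H$ such that $p(\mathbf Y)$ acts as $D_p$ on invariant polynomials. There is a ring involution of $\mathcal H$ with $X_j\leftrightarrow\mathbf Y_j$ and $q\mapsto q^{-1}$.

The roots are $\pm\mathbf e_j\pm\mathbf e_k$ and $\pm2\mathbf e_j$. A root is positive if its first nonzero coordinate is. Put $\alpha^\vee=2\alpha/(\alpha\cdot\alpha)$ and
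$$z=(X_1/X_2,\dots,X_{n-1}/X_n,X_n),\qquad \delta=(n,n-1,\dots,1).$$
Write $\mu\ge0$ if $X^\mu$ is a monomial in $z$ with nonnegative exponents. Its degree is $|\mu|=\delta\cdot\mu$. Note that $T^\delta z=qz$.

Let $\mathcal O$ be the ring of quotients $f/d$, where $f,d$ are polynomials in $z$ with coefficients holomorphic in $(b,\kappa)$ and $d|_{z=0}=1$. By (K1), the coefficients of $D_p$ lie in $\mathcal O$. Comparing coefficients of $X^{-\lambda}$ in the eigenvalue equation of $P_\lambda$ gives
$$D_p|_{z=0}=p(\mathcal Y),\qquad \mathcal Y^\nu:=\hat\tau^\nu T^{-\nu}.$$

Let $h_1=1,h_2,\dots,h_{|W|}$ be the Laurent polynomials $\prod_jy_j^{k_j}(y_j+y_j^{-1})^{m_j}$ with $k_j\in\{0,1\}$ and $0\le m_j\le n-j$.

**Lemma 1.** For $\nu\in\mathbb Z^n$ there is a matrix $B_\nu(z,Y)$ over $\mathcal O\otimes\mathbb C[Y^{\pm1}]^W$ with the following property. If $D_pf=p(Y)f$ for all $p$, then $U=(h_i(\mathcal Y)f)_i$ satisfies $\mathcal Y^\nu U=B_\nu U$.

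The vectors $(h_i(wY))_i$, $w\in W$, are eigenvectors of $B_\nu(0,Y)$ with eigenvalues $(wY)^\nu$. They form a basis when the points $wY$ are distinct.

*Proof.* Give $y^\nu$ the degree $\|\nu\|_1$. Let $p$ run over monomials in the $\mathsf s_m$. By Artin's basis of polynomials over symmetric polynomials, the products $h_ip$ with $\deg h_i+\deg p\le d$ form a basis of the Laurent polynomials of degree at most $d$.

By (K1), the corresponding operators $h_i(\mathcal Y)D_p$ are $\mathcal O$-combinations of the $\mathcal Y^\nu$ with $\|\nu\|_1\le d$. The square matrix of these combinations is a constant invertible matrix at $z=0$, so it is invertible over $\mathcal O$. Expand $\mathcal Y^\nu h_i(\mathcal Y)$ in these operators and apply it to $f$. This defines $B_\nu$.

At $z=0$ the expansion is an identity of Laurent polynomials, and evaluating it at $wY$ gives the eigenvectors. They form a basis because the $h_i$ span the functions on any $W$-orbit. ∎

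The next series is the basic Harish-Chandra series; compare [LS, St].

**Lemma 2.** There is a formal series $\Phi(X,Y)=\sum_{\mu\ge0}\Gamma_\mu(Y)X^\mu$ with rational coefficients and $\Gamma_0=1$ such that:

1. $X^{-\lambda}\Phi(X,\hat\tau q^\lambda)$ is the monic Koornwinder polynomial, and $\Psi=e((\hat\rho-v)\cdot u)\Phi$ satisfies $D_p\Psi=p(Y)\Psi$.
2. For each $w\in W$, the series $F(u,wv)$ formally satisfies all equations (b), where
$$F(u,v)=\hat c(v)\,e\big(-(u-\rho)\cdot(v-\hat\rho)\big)\,\Phi(X,Y)\,\tilde\Phi(\tilde X,\tilde Y).$$
3. As a function of $\omega$, $\Gamma_\mu$ has poles only on hypersurfaces $b=b_0$ with $b_0^2\in\mathbb Q$, and $\alpha\cdot v=kb+l/b$ with $\alpha>0$, $k\in\mathbb Z_{\ge1}$, $l\in\mathbb Z$.

*Proof.* The equation $D_p\Psi=p(Y)\Psi$ has the form
$$\big(p(Y)-p(Yq^{-\mu})\big)\Gamma_\mu=\sum_{0\le\mu'<\mu}(\text{holomorphic function of }\omega)\,\Gamma_{\mu'}.\tag{1}$$
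Define $\Gamma_\mu$ by (1) with $p=p_1$. At $Y=\hat\tau q^\lambda$, with generic parameters, the factor on the left is nonzero for $\mu>0$. So the recursion produces the coefficients of the monic polynomial.

The points $\hat\tau q^\lambda$ with $\lambda$ far from the walls are Zariski dense. Hence (1) holds for all $p$. This proves part 1.

The ratio $\hat c(v+b\nu)/\hat c(v)$ is rational in $Y$. The series $\tilde\Phi$ is $b\mathbb Z^n$-periodic in $u$ and in $v$. Thus $D_pF=p(Y)F$, and the equation $\hat D_pF=p(X)F$ reduces to rational identities in $Y$. These hold at the points $\hat\tau q^\lambda$ by (K2), hence identically. Symmetry under $b\to b^{-1}$ and $W$-invariance of the operators complete part 2.

Invariant polynomials separate $W$-orbits. By (1), $\Gamma_\mu$ is therefore holomorphic unless $v-wv=b\mu'+m/b$ for some $w\in W$, $0<\mu'\le\mu$ and $m\in\mathbb Z^n$. This condition has codimension one only in two cases. Either $w=1$ and $b^2\in\mathbb Q$, or $w=s_\alpha$ and both $\mu'$ and $m$ are integer multiples of $\alpha^\vee$. Polar sets have pure codimension one, so part 3 follows. ∎

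**Lemma 3.** Put
$$\Theta(\omega)=\sum_{m\ge1}\ \sum_{w,w'\in W}\log^+\big|1-q^mY^{w\delta-w'\delta}\big|^{-1}.$$
For $\omega$ in a compact set, $|\Gamma_\mu(wY)|\le C^{|\mu|+1}e^{\Theta(\omega)}$. The function $\Theta^{1/2}$ is locally integrable. Near a point with $b\notin\mathbb R$ there is a holomorphic $\Delta\not\equiv0$ such that $|\Delta|e^\Theta$ is bounded.

*Proof.* Write $(h_i(\mathcal Y)\Psi)_i=e((\hat\rho-v)\cdot u)V(z,Y)$ with $V=\sum V_\mu X^\mu$. The first entry of $V$ is $\Phi$. Lemma 1 gives $V(qz)=Y^\delta B_{-\delta}(z)V(z)$. So $y_m=\sum_{|\mu|=m}\|V_\mu\|$ satisfies
$$y_m\le r_m\sum_{k=1}^mC^ky_{m-k},\qquad r_m=\max\big(1,\|(q^m-Y^\delta B_{-\delta}(0))^{-1}\|\big).$$
By induction, $y_m\le(2C)^mr_1\cdots r_m\,y_0$. By Cramer's rule and Lemma 1, $\log r_m$ is at most a constant plus the $m$-th term of $\Theta$. Since $\Theta$ is $W$-invariant, the bound follows.

Use $b^2$ and $bv$ as coordinates. For $y\in\mathbb C^*$ we have
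$$\int_0^1\log^+|1-y\,e(ms)|^{-1}\,ds\le C\min(|y|,|y|^{-1}).$$
So the integral of $\Theta$ over a bounded interval of $\operatorname{Re}b^2$ is at most
$$C\sum_{m\ge1}e^{-2\pi m|\operatorname{Im}b^2|}\le C'/|\operatorname{Im}b^2|.$$
By Cauchy–Schwarz, the same integral of $\Theta^{1/2}$ is $O(|\operatorname{Im}b^2|^{-1/2})$, which is locally integrable.

If $|q|\ne1$, the terms of $\Theta$ with large $m$ have a locally bounded sum. Take $\Delta$ to be the product of the finitely many remaining factors. ∎

## 3. Cancellation of poles

Consider the formal sum
$$S=\hat E(v)\sum_{w\in W}F(u,wv)=\sum_\iota C_\iota(\omega)\,e(\xi_\iota(\omega)\cdot u),\tag{2}$$
where $\iota=(w,\mu,\mu')$ with $\mu,\mu'\ge0$, and $\xi_\iota=\hat\rho-wv+b\mu+\mu'/b$. A *cluster at $\omega_0$* is the set of all $\iota$ with a given value of $\xi_\iota(\omega_0)$. Clusters are finite because $\operatorname{Re}b>0$.

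**Proposition 4.** The sum of the terms of (2) over a cluster at $\omega_0$ is holomorphic for $\omega$ near $\omega_0$ and all $u$.

A cluster at $\omega_0$ is a union of clusters at each nearby point. So it suffices to prove the proposition at generic points of the possible polar hypersurfaces. The factor $\hat E$ removes the poles of the numerator of $\hat c$. By Lemma 2, what remains are the hypersurfaces $\alpha\cdot v=kb+l/b$ with $k,l\in\mathbb Z$, and $b=b_0$ with $b_0^2$ rational. We treat them in turn.

### 3.1 Root hyperplanes

The next lemma is analogous to the conditions defining Chalykh's Baker–Akhiezer functions [Ch].

**Lemma 5.** Let $\omega$ be a generic point of $\alpha\cdot v=kb+l/b$, with $\alpha>0$. Then the coefficients of $f(v):=\epsilon F(u,v+\epsilon\alpha^\vee)$ are regular at $\epsilon=0$. Moreover $f(v)\equiv f(s_\alpha v)$, where $\equiv$ means equality at $\epsilon=0$.

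*Proof.* Fix a coset $\mathcal L$ of $b\mathbb Z^n$ consisting of such points. On $\mathcal L$ the integer $l$ is constant. Call $k$ the level of $v\in\mathcal L$, and put $sv=v-kb\alpha^\vee$. The map $s$ reverses the level and acts on $Y$ as $s_\alpha$. By genericity, two points of $\mathcal L$ have $W$-conjugate values of $Y$ only if they are equal or exchanged by $s$.

*Claim.* If $f$ is regular at all levels $\le0$, then it is regular on $\mathcal L$ and $f(v)\equiv f(sv)$.

We use induction on the level. Let $v'$ have positive level. Choose $\eta$ with $\alpha\cdot\eta>0$ and put $v=v'-b\eta$. Its level is some $k\ge-1$. The equation for $\hat D_{p_1}$ reads
$$(p_1(X)-p_1(\tau))f(v)=\sum_{\eta'}\hat A_{\eta'}\,\big(f(v+b\eta')-f(v)\big),\tag{3}$$
with $\hat A_{\eta'}$ evaluated at $v+\epsilon\alpha^\vee$.

Each $f$ on the right is a joint eigenfunction of the $D_p$. By interpolation there is an invariant polynomial $p^\epsilon$, holomorphic in $\epsilon$, such that $D_{p^\epsilon}$ fixes those located at $v'$ or $sv'$ and kills the others. Apply $D_{p^\epsilon}$ to (3). The left side remains regular.

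- If $k>0$, the right side becomes $\hat A_\eta f(v')$, and $\hat A_\eta$ is finite and nonzero at $\epsilon=0$. So $f(v')$ is regular. Now apply $D_{p^{-\epsilon}}$ to (3) at $sv$. Since $f(v)\equiv f(sv)$ and $\hat A_{s_\alpha\eta}(s_\alpha Y)=\hat A_\eta(Y)$, we get $f(v')\equiv f(sv')$.
- If $k=0$, the right side becomes $\hat A_\eta f(v')+\hat A_{s_\alpha\eta}f(sv')$. The two coefficients have simple poles with opposite nonzero residues, and $f(sv')$ is regular. So $f(v')$ is regular and $f(v')\equiv f(sv')$.
- If $k=-1$, then $\alpha=2\mathbf e_j$ and $v=sv'$. The right side becomes $\hat A_\eta(f(v')-f(v))$ plus a regular series. The factor $1-qY_j^2$ gives $\hat A_\eta$ a simple pole, and the same conclusion follows.

This proves the claim. It also holds with $b$ and $b^{-1}$ exchanged, for $\tilde sv=v-lb^{-1}\alpha^\vee$.

If $k,l\le0$, then $\Phi$ and $\tilde\Phi$ are regular by Lemma 2, and $\hat c$ has a simple pole. So $f$ is regular there. The claim gives regularity for $l\le0$ and all $k$. Its counterpart then gives regularity everywhere. Hence both symmetries hold everywhere, and $s\tilde sv=s_\alpha v$. ∎

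Since $s_\alpha(v+\epsilon\alpha^\vee)=s_\alpha v-\epsilon\alpha^\vee$, the series $F(u,v)$ and $F(u,s_\alpha v)$ have at most simple poles, with opposite residues. Applying this at $wv$ shows that the terms $w$ and $ws_\alpha$ of (2) cancel each other's poles, exponent by exponent. This proves Proposition 4 on the root hyperplanes.

### 3.2 Roots of unity

Let $\zeta$ be a primitive $N$-th root of unity. Let $A_\eta^{(N)}$ be $A_\eta$ with $(q,t,a_r,\hat a_0,X)$ replaced by $(1,t^N,a_r^N,\hat a_0^N,X^N)$. A similar Frobenius phenomenon for quiver varieties is studied in [KS].

**Lemma 6.** At $q=\zeta$,
$$D_{p_N}=p_N(\hat\tau)+\sum_\eta A^{(N)}_\eta\,(T^{N\eta}-1),$$
as an identity between the coefficients of the symbols $T^\nu$.

*Proof.* The polynomial $p_N(X)$ is $W$-invariant, and $p_N(X)+(q^N-1)X_1^{-N}$ is $s_0$-invariant. By (K3), $p_N(X)$ is central modulo $(q^N-1)\mathcal H$. Applying the involution shows that $p_N(\mathbf Y)$ is too.

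Write $D_{p_N}=\sum d_\nu T^\nu$. The commutator with an invariant $p(X)$ gives $d_\nu\cdot(p(q^\nu X)-p(X))=0$ at $q=\zeta$. So $d_\nu$ vanishes there unless $\nu\in N\mathbb Z^n$. By (K1) we have $\|\nu\|_1\le N$, so only $\nu=0$ and $\nu=N\eta$ remain.

In the expression of $p_N$ through the $\mathsf s_m$, every monomial other than $\mathsf s_1^N$ has fewer than $N$ factors. Each factor shifts each coordinate by at most one step. Hence
$$d_{N\eta}=\prod_{k=0}^{N-1}A_\eta(q^{k\eta}X).$$
At $q=\zeta$ this equals $A^{(N)}_\eta$, because $\prod_{k=0}^{N-1}(1-\zeta^ky)=1-y^N$. Finally, $D_{p_N}1=p_N(\hat\tau)$ determines $d_0$. ∎

Write $\log\Phi=\sum_{\mu>0}\ell_\mu X^\mu$. Then
$$T^\nu\Psi/\Psi=(\hat\tau/Y)^\nu\exp\sum_{\mu>0}(q^{\mu\cdot\nu}-1)\ell_\mu X^\mu.\tag{4}$$

**Lemma 7.** For generic values of the other variables, $\ell_\mu$ has at most a simple pole at $q=\zeta$, and none unless $\mu\in N\mathbb Z^n$. Moreover
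$$\sigma_\nu:=\lim_{q\to\zeta}(q^{N^2}-1)\ell_{N\nu}$$
is a rational function of $(t^N,a_r^N,\hat a_0^N,Y^N)$, and this function does not depend on $N$ or $\zeta$.

*Proof.* Insert (4) in $D_{p_1}\Psi/\Psi=p_1(Y)$. This expresses $(p_1(Yq^{-\mu})-p_1(Y))\ell_\mu$ as a polynomial, with regular coefficients, in the quantities $(q^{\mu'\cdot\eta}-1)\ell_{\mu'}$ with $\mu'<\mu$. At $q=\zeta$ the factor on the left has a simple zero if $\mu\in N\mathbb Z^n$, and is nonzero otherwise. Induction gives the first assertion. In particular, (4) is regular at $q=\zeta$ for all $\nu$.

Now let $q\to\zeta$ in $D_{p_N}\Psi/\Psi=p_N(Y)$. Lemma 6 gives
$$\sum_\eta A^{(N)}_\eta\Big((\hat\tau/Y)^{N\eta}\exp\Big(\sum_{\nu>0}(\nu\cdot\eta)\sigma_\nu X^{N\nu}\Big)-1\Big)=p_N(Y)-p_N(\hat\tau).$$
Written in the $N$-th powers of the variables, this equation does not depend on $N$ or $\zeta$. It determines the $\sigma_\nu$ recursively, since the coefficient $\sum_j\nu_j(Y_j^{-N}-Y_j^N)$ of $\sigma_\nu$ is nonzero. ∎

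Let $b_0^2=N'/N$ in lowest terms. At $b=b_0$, $q$ has order $N$ and $\tilde q$ has order $N'$. Since $Nb_0=N'/b_0$, we have $X^N=\tilde X^{N'}$ there, and likewise for $Y,t,a_r,\hat a_0$. To first order,
$$q^{N^2}-1\sim2\pi iN^2(b^2-b_0^2),\qquad \tilde q^{N'^2}-1\sim-2\pi iN^2(b^2-b_0^2).$$
By Lemma 7, each sum
$$\ell_{N\nu}X^{N\nu}+\tilde\ell_{N'\nu}\tilde X^{N'\nu}$$
is holomorphic at generic points of $b=b_0$. Its two terms have the same exponent there. All other terms of $\log(\Phi\tilde\Phi)$ are holomorphic individually. Each cluster sum of $\Phi\tilde\Phi$ is a polynomial in these holomorphic expressions. This completes the proof of Proposition 4. ∎

## 4. Non-real $b$

In this section $b\notin\mathbb R$, so $|q|$ and $|\tilde q|$ lie on opposite sides of 1. Put
$$\Omega_r=\{u:\ |z_j|<r,\ |\tilde z_j|<r\text{ for all }j\}.$$
This set is convex and contains arbitrarily large balls. We call $u$ *deep* if it lies in $\Omega_r$ for a sufficiently small $r$. For $x\in\pm\Lambda$, one of $|e(bx)|$ and $|e(x/b)|$ is at least 1. Hence $E$, $c$ and their duals have neither zeros nor poles at deep points.

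### 4.1 Convergence and continuation

By Lemma 3, near any $\omega_0$ there is a holomorphic $\Delta(\omega)\not\equiv0$ such that $\Delta F(u,wv)$ is a series of holomorphic functions converging absolutely and locally uniformly for deep $u$. Ideals of holomorphic germs are closed under uniform limits. So Proposition 4 shows that $S$ is holomorphic for $\omega$ near $\omega_0$ and deep $u$. By Lemma 2 it satisfies (b).

The shifts $\tilde T^\nu$ commute with the $D_p$. Thus, for any solution $f$ of the two families of equations in $u$, the vector $U_f=(h_i(\mathcal Y)h_{i'}(\tilde{\mathcal Y})f)_{i,i'}$ satisfies
$$\mathcal Y^\nu\tilde{\mathcal Y}^{\nu'}U_f=(B_\nu\otimes\tilde B_{\nu'})U_f.\tag{5}$$
For one choice of sign, translation by $d=\pm(b-b^{-1})\delta$ contracts both $z$ and $\tilde z$. Equation (5) expresses $U_f(u)$ through $U_f(u+d)$. Iterating continues $S$ meromorphically to all $u$.

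The denominators of the $B_\nu$ do not involve $v$ and equal 1 at $z=0$. This gives:

**(P)** The polar set of $S$ is invariant under translations in $v$. The same holds with $(b,\kappa)$ fixed, and then $S$ is holomorphic on $\Omega_r\times\mathbb C^n$ for some $r>0$.

Define $R=S/(\mathcal N\hat E(v))$.

**Lemma 8.** Let $\kappa$ be generic, $u$ deep, and $v_0=\hat\rho+b\lambda+b^{-1}\lambda'$. Each $F(u,wv)$ is holomorphic near $v=v_0$. Its value there is $\mathcal NP_\lambda(X)\tilde P_{\lambda'}(\tilde X)$ if $w=1$, and zero otherwise. In particular (e) holds.

*Proof.* By genericity, $\alpha\cdot v_0\notin b\mathbb Z+b^{-1}\mathbb Z$ for all roots $\alpha$, and $\hat E(v_0)\ne0$. So all coefficients are holomorphic, and hence so is the sum.

If $w\ne1$, there is a simple root $\alpha$ with $\beta=-w\alpha>0$. If $\alpha=\mathbf e_j-\mathbf e_{j+1}$, then $g+\beta\cdot wv_0\in-\Lambda$. If $\alpha=2\mathbf e_n$, then $\hat\gamma_0+\frac12\beta\cdot wv_0\in-\Lambda$. In both cases $\hat c(wv_0)=0$.

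For $w=1$, note that $\hat c(v+b\lambda)/\hat c(v)$ is $b^{-1}\mathbb Z^n$-periodic. So $\hat c(v_0)/\hat c(\hat\rho)$ is the product of the ratio in (K2) and its tilde version. Now use part 1 of Lemma 2. ∎

### 4.2 Uniqueness and duality

We use the usual uniqueness of exponential expansions. Suppose that $\sum_\xi\pi_\xi(u)e(\xi\cdot u)$ converges absolutely and locally uniformly to zero for deep $u$. Suppose that the $\pi_\xi$ are polynomials of bounded degree, and that for each $C$ only finitely many $\xi$ have $\operatorname{Re}(\delta\cdot\xi)\le C$. Then all $\pi_\xi$ vanish. To see this, replace $u$ by $u+is\delta$ and consider the dominant terms as $s\to+\infty$.

**Proposition 9.** Fix $b\notin\mathbb R$ and generic $\kappa$. Let $G(u,v)$ be a meromorphic solution of (b) with $G(\rho,v)=1$. Suppose that the polar set of $E(u)G$ is $\mathbb C^n\times\mathcal Z$, where $\mathcal Z$ is disjoint from some $\Omega_r$ and may be empty. Then $G=R$.

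*Proof.* **Step 1: expansion.** Let $v$ be generic. Let $\mathcal M(z)$ be the matrix with columns $V(z,wY)$, in the notation of the proof of Lemma 3. By Lemma 1 it continues meromorphically in $u$ and is invertible for small $z$. Put
$$K=(\mathcal M\otimes\tilde{\mathcal M})^{-1}U_G.$$
By (5),
$$\mathcal Y^\nu K_{ww'}=(wY)^\nu K_{ww'},\qquad \tilde{\mathcal Y}^\nu K_{ww'}=(w'\tilde Y)^\nu K_{ww'}.$$
The functions $K_{ww'}$ are holomorphic for deep $u$. The lattice $(b\mathbb Z+b^{-1}\mathbb Z)^n$ is cocompact, so they are entire.

The function $e((wv-\hat\rho)\cdot u)K_{ww'}$ is $b\mathbb Z^n$-periodic, so it is a Laurent series in $\tilde X$. A monomial $\tilde X^m$ can occur in it only if $w'\tilde Y=\tilde q^{-m}w\tilde Y$. For generic $v$ this forces $w=w'$ and $m=0$. The first entry of $U_G$ is therefore
$$G(u,v)=\sum_wk_w(v)F(u,wv).\tag{6}$$
The formula for $K$ shows that the $k_w$ are meromorphic in $v$.

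**Step 2: periodicity.** Apply $\hat D_{p_1}-p_1(X)$ to (6). This gives
$$\sum_{w,\eta}\hat A_\eta(Y)\big(k_w(v+b\eta)-k_w(v)\big)F(u,w(v+b\eta))=0.$$
For generic $v$ these series have distinct leading exponents, so they are linearly independent. Hence $k_w$ is $b\mathbb Z^n$-periodic. In the same way it is $b^{-1}\mathbb Z^n$-periodic.

**Step 3: the $k_w$ are constant.** We first show that at a deep point $v_0$ the index $(w,0,0)$ forms a cluster by itself.

Write $v_0=bx-y/b$ with $x,y\in\mathbb R^n$. Since $v_0$ is deep, $x$ and $y$ lie in the same open Weyl chamber. If $(w',\mu,\mu')$ lies in the cluster of $(w,0,0)$, then
$$\mu=w'x-wx,\qquad \mu'=wy-w'y.$$
The $2n$ distinct numbers $\pm x_j$ are ordered in the same way as the $\pm y_j$. So if $w\ne w'$, the first nonzero coordinates of $\mu$ and $\mu'$ have opposite signs. This contradicts $\mu,\mu'\ge0$.

Suppose that $k_w$ has a polar hypersurface. By periodicity it has one through a deep point $v_0$. Restrict (6) to a generic line through a generic such point, and expand in a Laurent series in the line parameter. The negative coefficients vanish, since $G$ is holomorphic there for deep $u$. By uniqueness of exponential expansions, they vanish cluster by cluster. Hence $k_w(v)\hat c(wv)$ has no pole. But $\hat c(wv_0)$ is finite and nonzero, by the observation on $\pm\Lambda$ at the start of this section. This is a contradiction.

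So $k_w$ is entire and periodic under a cocompact lattice, hence constant.

**Step 4: the constants.** By (6) and Lemma 8, $G$ is holomorphic near $(u,w^{-1}\hat\rho)$ for deep $u$, with value $k_w\mathcal N$. Thus $w^{-1}\hat\rho\notin\mathcal Z$, and $G(u,w^{-1}\hat\rho)=k_w\mathcal N$ wherever $E(u)\ne0$. Taking $u=\rho$ gives $k_w=1/\mathcal N$. ∎

By (P) and Lemma 8 for the dual couplings, $G(u,v)=\hat R(v,u)$ satisfies the hypotheses of Proposition 9. Hence $R(u,v)=\hat R(v,u)$, that is,
$$E(u)S(u,v)=\hat E(v)\hat S(v,u).$$
This holds for generic $\kappa$, and so as an identity of meromorphic functions.

By (P), the polar set of this function is invariant under translations in both $u$ and $v$. It misses the deep points $u$, so it is empty. This is (a). Invariance in $v$ and under $b\to b^{-1}$ is clear from (2). Duality then gives (c) and the rest of (d). Uniqueness is Proposition 9 with $\mathcal Z=\emptyset$. Theorem A is proved on $\{b\notin\mathbb R\}$.

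## 5. Crossing the real axis

We need two standard tools. The first is the Hardy–Littlewood argument; see [FS, §9]. Let $\mathcal P$ be a ball in a complex vector space. Let $\mathbb D_r\subset\mathbb C^n$ be the polydisc of radius $r$ about a fixed centre.

**Lemma 10.**

1. If $\Xi^{1/2}\in L^1(\mathcal P)$, the holomorphic functions $f$ on $\mathcal P$ with $\log^+|f|\le\Xi$ almost everywhere are locally uniformly bounded.
2. Let $\mathcal P'\subset\mathcal P$ be open and nonempty, and let $\mathcal P''\Subset\mathcal P$ be a ball. There is $\vartheta\in(0,1)$ with the following property. Let $r\ge1$, and let $f$ be holomorphic, bounded by $M_1$ on $\mathcal P\times\mathbb D_1$ and by $M_2$ on $\mathcal P'\times\mathbb D_r$. Then its Taylor series in the second variable converges on $\mathcal P''\times\mathbb D_{r^\vartheta/2}$, and is bounded there by $2^nM_1^{1-\vartheta}M_2^\vartheta$.

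*Proof.* (1) The function $\psi=\log^+|f|$ is subharmonic. After shrinking $\mathcal P$ we may assume it is bounded. Let $D$ be the real dimension, and put
$$m=\sup_\omega\operatorname{dist}(\omega,\partial\mathcal P)^{2D}\psi(\omega).$$
At a point at distance $2s$ from the boundary, the mean value inequality on the ball of radius $s$ gives
$$\psi\le Cs^{-D}(ms^{-2D})^{1/2}\int_{\mathcal P}\Xi^{1/2}.$$
Thus $m\le C'm^{1/2}$, with $C'$ independent of $f$.

(2) The two-constants theorem gives $\vartheta$ such that $\sup_{\mathcal P''}|h|\le(\sup_{\mathcal P}|h|)^{1-\vartheta}(\sup_{\mathcal P'}|h|)^\vartheta$ for all holomorphic $h$. By Cauchy's estimates, a Taylor coefficient of $f$ of degree $k$ is then at most $M_1^{1-\vartheta}M_2^\vartheta r^{-\vartheta k}$ on $\mathcal P''$. Summing gives the bound. ∎

**End of the proof of Theorem A.** Let $\mathcal P$ be a small ball around a point $\omega_0$ with $b_0>0$, on whose closure $|\arg b|<\pi/24$. Centre the polydiscs at $is\delta$ with $s$ large. Then $z$ and $\tilde z$ are as small as we wish on $\mathcal P\times\mathbb D_1$. By Lemma 3,
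$$\sum_\iota|C_\iota\,e(\xi_\iota\cdot u)|\le e^{\Xi(\omega)}\quad\text{on }\mathcal P\times\mathbb D_1,\qquad \Xi=C+\Theta+\tilde\Theta+\sum_w\log^+|\hat c(wv)|,\tag{7}$$
and $\Xi^{1/2}\in L^1(\mathcal P)$.

Ordinary partial sums of (2) have poles, because they cut through clusters. We remove these poles with a Blaschke product. For $\iota=(w,\mu,\mu')$ put $|\iota|=|\mu|+|\mu'|$ and
$$\theta_\iota=C_0+\delta\cdot\xi_\iota=\theta_{w,|\mu|,|\mu'|},\qquad \theta_{w,k,l}=C_0+\delta\cdot(\hat\rho-wv)+kb+l/b.$$
For large $C_0$ we have $|\arg\theta_{w,k,l}|<\pi/24$ and $|\theta_{w,k,l}|\asymp1+k+l$ on $\mathcal P$. So there is $C_1$ such that, for $M\ge1$, any cluster meeting $\{|\iota|\le M\}$ lies in $\{|\iota|\le C_1M\}$. Define
$$\chi_M(\theta)=\prod_{w\in W}\ \prod_{\substack{k,l\ge0\\M<k+l\le C_1M}}\frac{\theta_{w,k,l}^3-\theta^3}{\theta_{w,k,l}^3+\theta^3},\qquad S_M=\sum_{|\iota|\le M}\chi_M(\theta_\iota)\,C_\iota\,e(\xi_\iota\cdot u).$$

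Each ratio $(\theta_\iota/\theta_{w,k,l})^3$ has positive real part, so $|\chi_M(\theta_\iota)|\le1$. For fixed $\iota$ there are $O(M^2)$ factors, each equal to $1+O(M^{-3})$. Hence $\chi_M(\theta_\iota)\to1$.

*The function $S_M$ is holomorphic on $\mathcal P\times\mathbb C^n$.* Fix $\omega_1\in\mathcal P$. Since $\chi_M(\theta_\iota)$ vanishes identically for $M<|\iota|\le C_1M$, we may write $S_M$ as a sum over complete clusters at $\omega_1$. On one cluster, Weierstrass division by $\prod_\iota(\theta-\theta_\iota)$ replaces $\chi_M$ by a polynomial in $\theta$ with coefficients holomorphic near $\omega_1$. Multiplying each term by $\theta_\iota$ is the same as applying the operator $C_0+(2\pi i)^{-1}\delta\cdot\nabla_u$. So holomorphy follows from Proposition 4.

By (7) and part 1 of Lemma 10, the $S_M$ are locally uniformly bounded on $\mathcal P\times\mathbb D_1$. They converge to $S$ wherever $b\notin\mathbb R$ and $\Xi<\infty$. By Vitali's theorem, $S$ extends holomorphically to $\mathcal P\times\mathbb D_1$.

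Shrink $\mathcal P$ slightly, so that $E(u)S$ is bounded on $\mathcal P\times\mathbb D_1$. Choose a ball $\mathcal P'\Subset\mathcal P$ on whose closure $b\notin\mathbb R$. By Section 4, $E(u)S$ is bounded on $\mathcal P'\times\mathbb D_r$ for every $r$. Part 2 of Lemma 10, with $r\to\infty$, extends it holomorphically to all $u$ for $\omega$ near $\omega_0$.

This proves (a) for all $\operatorname{Re}b>0$. The identities (b)–(e) and uniqueness follow by analytic continuation from non-real $b$. ∎

## 6. Proof of Theorem B

**The operators.** We have $X=a_0Z$ and $a_0^2=\hat a_0\hat a_1\hat a_2\hat a_3/q$. Direct substitution gives
$$\mathsf a(a_0y)=\frac{(1-a_0^2y)\prod_{r=1}^3(1-\hat a_0\hat a_ry)}{\hat a_0(1-a_0^2y^2)(1-qa_0^2y^2)},\qquad \mathsf a\Big(\frac1{a_0y}\Big)=\frac{\hat a_0(1-y)\prod_{1\le r<s\le3}(1-\hat a_r\hat a_sy/q)}{(1-a_0^2y^2)(1-a_0^2y^2/q)}.$$
Also $X_jX_l=a_0^2Z_jZ_l$ and $X_j/X_l=Z_j/Z_l$. Replace $z$ by $(Z_1/Z_2,\dots,Z_{n-1}/Z_n,Z_n)$. By (K1), the coefficients of every $D_p$ are again quotients $f/d$ with $d|_{z=0}=1$. Now $f$ and $d$ are *polynomial* in $\hat a_1,\hat a_2,\hat a_3$.

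As $L\to+\infty$, both $\hat a_r$ and $\tilde{\hat a}_r$ tend to zero for $r\in I$. Hence $D^I_m$ exists. The quantities $a_0\hat{\mathsf a}(y)$ and $a_0(\tau_j+\tau_j^{-1})$ converge, so $\hat D^I_m$ exists by the homogeneity in (K1). Also $a_0^m\mathsf s_m(X)\to\mathrm{el}_m(Z^{-1})$.

**A uniform bound.** The proofs of Lemmas 1 and 3 apply in the new coordinates, uniformly for $\hat a_1,\hat a_2,\hat a_3$ in bounded sets. Thus the numerators and denominators of the $B_\nu$ converge. The coefficients of $\Phi$, as a series in $Z$, converge off their poles. They obey the bound of Lemma 3 uniformly in $L$, and $\Theta$ does not depend on $L$.

The factor $\hat c(wv)$ converges, since $\phi(x+iL)\to1$. The exponential factor in $F$ does not depend on $L$, since $u-\rho=x-\rho^\circ$.

Put $\mathcal E_L=\mathcal NE^I\hat E^IR$. The omitted factors of $E\hat E$ have arguments tending to $\pm i\infty$, while the zeros of $\mathsf E$ lie in the sector $|\arg x|\le|\arg b|$. So by Theorem A(a), $\mathcal E_L$ is holomorphic on any given compact set once $L$ is large.

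Let $\mathcal P$ be a small ball around any value of $b$, $v$ and the remaining couplings. Let $\mathbb D_1$ be a deep polydisc in $x$. The estimate (7) holds for $\mathcal E_L$ with a majorant independent of $L$. By part 1 of Lemma 10, after shrinking $\mathcal P$, the $\mathcal E_L$ are uniformly bounded on $\mathcal P\times\mathbb D_1$.

**Convergence.** Choose a ball $\mathcal P'\Subset\mathcal P$ whose closure avoids real $b$ and the hypersurfaces $\alpha\cdot v\in b\mathbb Z+b^{-1}\mathbb Z$. Over $\mathcal P'$, dominated convergence shows that $\mathcal E_L$ converges for deep $x$.

Equation (5) extends this convergence to each $\mathcal P'\times\mathbb D_r$, away from the zeros of the limiting denominators. These form a proper analytic subset. Since the $\mathcal E_L$ are holomorphic, the maximum principle extends the convergence across it.

Now apply part 2 of Lemma 10 to $\mathcal E_L-\mathcal E_{L'}$, with a slightly smaller $\mathcal P'$. Here $M_1$ is bounded, and $M_2\to0$ for each $r$ as $L,L'\to\infty$. So $\mathcal E_L$ converges locally uniformly on $\mathcal P\times\mathbb C^n$.

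The factor $\mathcal N$ also converges. The symmetries, equations and special values of $\mathcal C$ are now the limits of (b), (d), (e) and the dual of (e). Taking $\lambda'=0$ shows in particular that $H_\lambda$ and $J_\lambda$ exist.

**The limit $L\to-\infty$.** Put $R^*(b,\kappa;u,v)=\overline{R(\bar b,\bar\kappa;\bar u,\bar v)}$. This operation inverts all multiplicative parameters and variables. That inversion leaves $\mathsf a$ and $\mathsf t$ unchanged. The operation also preserves the divisors of $\mathsf E$ and $\phi$. By (K1), $R^*$ satisfies (a)–(c), so $R^*=R$ by uniqueness. Hence the limit as $L\to-\infty$ exists and equals $\mathcal C^*$. ∎
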